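\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hspace*{2ex}\hfill$\square$\medskip}

\title{Non-collision probability for a dense cloud of random walks:\\
a variational principle in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Of order $N^d$ independent random walks on $\Z^d$, $d\geq2$, start from distinct sites of a box with side of order $N$. We prove that the probability that no two of them meet up to time $tN$ is $\exp\{-(I_t+o(1))N^{d+1}\}$, where $I_t$ is the minimum of a convex hydrodynamic action. This follows from a large deviation principle for the density and current of the non-colliding walks. It holds for every initial density profile, full occupation included, and the rate is also identified when the final positions are prescribed. For $d\geq3$ we obtain the exponential rate of the probability of never colliding. We also show that $n$ walks started from any distinct sites never collide with probability at least $\exp\{-Cn^{1+1/d}\}$, and that this order is optimal.
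\end{abstract}

\section{Results, background and strategy}

\subsection{Main results}

Let $d\geq2$ and put one particle on each site of a finite set $A\subset\Z^d$. Under $P_A$ the particles $Z_x$, $x\in A$, perform independent simple random walks in continuous time, with jump rate 1. We write $Z(s)$ for the set of occupied sites, and $\tau$ for the first {\em collision time}, the first time at which two particles are on the same site.

A {\em profile} is a compactly supported measurable function $\mu:\R^d\to[0,1]$, and $m=\int\mu$ is its mass. A sequence of sets $(A_N)$ {\em has profile} $\mu$ if the sets $A_N/N$ lie in a fixed ball and $N^{-d}\sum_{x\in A_N}\delta_{x/N}$ converges weakly to $\mu(x)dx$. For instance, a fully occupied cube of side $N$ has for profile the indicator of a unit cube.

For $\zeta=(u,p)\in\R\times\R^d$, an integer $\ell\geq1$ and $T>0$, set
$$
W(\ell,T;\zeta):=\max_{A\subset\{1,\dots,\ell\}^d}
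E_A\Big[\exp\sum_{x\in A}\big(uT+p\cdot(Z_x(T)-x)\big)\,;\ \tau>T\Big].
$$
We define a Hamiltonian and a Lagrangian by
$$
H(\zeta):=\inf_{\ell,T}\frac{\ln W(\ell,T;\zeta)}{T\ell^d},
\qquad
\Lag(\rho,j):=\sup_{u,p}\,\{u\rho+p\cdot j-H(u,p)\}.
$$
They depend only on $d$. The number $\Lag(\rho,j)$ will be the cost, per unit of volume and time, of maintaining density $\rho$ and current $j$ without collision.

Fix $t>0$. A {\em test function} is an element $\zeta=(u,p)$ of $C_c^\infty([0,t]\times\R^d;\R^{1+d})$. Let $\mathcal M$ be the space of finite $\R^{1+d}$-valued measures on $[0,t]\times\R^d$, with the topology of convergence against test functions. The empirical density and current form the element $\Xi_N$ of $\mathcal M$ given by
$$
\langle\zeta,\Xi_N\rangle:=\frac1{N^{d+1}}\sum_{x\in A}\int_0^{tN}
\Big[u\Big(\frac sN,\frac{Z_x(s)}N\Big)ds
+p\Big(\frac sN,\frac{Z_x(s-)}N\Big)\cdot dZ_x(s)\Big].
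$$
A {\em flow} issued from $\mu$ is an integrable function $\xi=(\rho,j)$ on $[0,t]\times\R^d$ such that $0\leq\rho\leq1$ and, in the sense of distributions,
$$
\partial_s\rho+\dv j=0,\qquad\rho_0=\mu .
$$
Then $s\mapsto\rho_s$ has a weakly continuous version on $[0,t]$, of constant mass. The {\em action} of the flow is
$$
S(\xi):=\int_0^t\!\!\int_{\R^d}\Lag(\rho,j)\,dx\,ds .
$$
Given $\mu$, we set $S:=+\infty$ on all other elements of $\mathcal M$.

\begin{thm}\label{thm1}
Let $d\geq2$, $t>0$, and let $(A_N)$ have a profile $\mu$ of mass $m>0$.
\begin{itemize}
\item[i)] The function $S$ is convex and has compact level sets. For every closed set $F$ and every open set $O$ of $\mathcal M$,
\begin{align*}
\limsup_{N\to\infty}\frac1{N^{d+1}}\ln P_{A_N}(\tau>tN,\ \Xi_N\in F)&\leq-\inf_FS,\\
\liminf_{N\to\infty}\frac1{N^{d+1}}\ln P_{A_N}(\tau>tN,\ \Xi_N\in O)&\geq-\inf_OS.
\end{align*}
In particular, with $I_t(\mu):=\min S$, which belongs to $(0,tm]$,
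$$
P_{A_N}(\tau>tN)=\exp\big\{-(I_t(\mu)+o(1))N^{d+1}\big\}.
$$
\item[ii)] If $(A'_N)$ has profile $\nu$ and $|A'_N|=|A_N|$, then
$$
\lim_{N\to\infty}\frac1{N^{d+1}}\ln P_{A_N}\big(\tau>tN,\ Z(tN)=A'_N\big)
=-\min\{S(\xi):\rho_t=\nu\}>-\infty .
$$
\end{itemize}
\end{thm}

\noindent{\bf Remark:} Conditionally on $\{\tau>tN\}$, the measure $\Xi_N$ therefore concentrates on the compact convex set of minimizers of $S$. No microscopic regularity is asked of $A_N$.
\medskip

In transient dimensions the time horizon can be infinite.

\begin{thm}\label{thm2}
Let $d\geq3$.
\begin{itemize}
\item[i)] There is $C=C(d)<\infty$ such that, for every finite $A\subset\Z^d$,
$$P_A(\tau=\infty)\geq\exp\{-C|A|^{1+1/d}\}.$$
\item[ii)] If $(A_N)$ has a profile $\mu$ of positive mass, then $I_\infty(\mu):=\sup_tI_t(\mu)$ belongs to $(0,\infty)$ and
$$P_{A_N}(\tau=\infty)=\exp\big\{-(I_\infty(\mu)+o(1))N^{d+1}\big\}.$$
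\end{itemize}
\end{thm}

\subsection{Background}

Gaudilli\`ere \cite{Ga} bounded the non-collision probability of $n$ planar walks from below by $(\ln T)^{-Cn^4}$, for large $T$ and in the presence of fixed obstacles. The bound was designed for clouds of particles in a lattice gas, so its dependence on $n$ mattered, and the paper closes by asking for the true dependence. It also gives a lower bound $e^{-Cn^4}$ for the probability that Brownian spheres with a fixed initial spacing never collide in dimension $d\geq3$.

For fixed $n$ the planar question was settled by Cox, Merle and Perkins \cite{CMP}, with a second proof in \cite{LTZ}. Without obstacles the probability is equivalent to a constant times $(\ln T)^{-n(n-1)/2}$, as if the pairs were independent. The extent of this independence when $n$ grows is studied, for exponential moments of collision times, in \cite{CZ} and \cite{Li}. There $n$ is at most of order $\sqrt{\ln T}$.

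We treat a gas of positive density, where $n$ is a power of $T$ and the pairs are far from independent. For a full cube in dimension $d\geq3$, the product over all pairs of the probabilities of never meeting is $\exp\{-\Theta(n^{1+2/d})\}$. Theorem~\ref{thm2} shows that the true exponent is $1+1/d$.

In dimension one this regime is classical. The Karlin--McGregor determinant \cite{KM} gives the probability in Theorem \ref{thm1}-ii). For Brownian motions its large $n$ limit was predicted by Matytsin \cite{Ma} and established by Guionnet and Zeitouni \cite{GZ}. For the lattice paths encoded by planar tilings, the corresponding result is the variational principle of Cohn, Kenyon and Propp \cite{CKP}. At the same scale, Olla and Tsai \cite{OT} gave non-matching bounds for the totally asymmetric exclusion process. Abanov \cite{Ab} proposed that rare events of one-dimensional quantum fluids are governed by a hydrodynamic action in imaginary time. On the lattice he derived it, heuristically, for free fermions.

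These works use determinants or height functions, and neither tool is available for $d\geq2$. The closest result we know of is the large deviation principle of Chandgotia, Sheffield and Wolfram \cite{CSW} for dimers in three dimensions. Like ours, it concerns divergence-free flows and depends on patching microscopic configurations together, but the model and the patching method are different. We know of no earlier variational principle for non-colliding lattice walks in dimension $d\geq2$.

\subsection{Strategy and notation}

We repeatedly use one monotonicity property: if a family of walks does not collide, then neither does any subfamily. In section \ref{s:upper} it gives the upper bounds. It also lets us discard fast particles.

The difficulty is the lower bound. In the definition of $H$ the initial configuration is optimized and particles leave the box freely, so nothing says that optimal pieces fit together. In section \ref{s:lower} we first show, by a G\"artner--Ellis argument (see \cite{DZ}), that each point of differentiability of $H$ provides a homogeneous non-colliding flow of the right cost. Next, we approximate a general flow by one which takes only such values outside a small set. For this we use the localized plane waves of convex integration \cite{Ta,DS}. Finally we glue the pieces, in boxes much wider than their duration. Particles near the sides of a box are kept still, and the resulting error in the flux is repaired by a routing algorithm in the style of \cite{ACG}.

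Section \ref{s:escape} deals with infinite time, using the Lov\'asz local lemma.

\subsubsection*{Notation}

Constants $c$ and $C$ may change from line to line. Cubes are parallel to the axes, and neighbourhoods of sets in $\R^d$ refer to the sup norm. We omit integer parts when cubes and translations are scaled by $N$, since the rounding affects no limit. We write
$$
\psi(p):=\frac1d\sum_{k=1}^d(\cosh p_k-1),
\qquad
\mathcal D:=(0,1)\times\R^d .
$$
The total number of jumps up to time $tN$ is Poisson with mean $|A_N|tN$. Hence
\begin{equation}\label{poisson}
\lim_{M\to\infty}\limsup_{N\to\infty}\frac1{N^{d+1}}
\ln P_{A_N}\big(\mbox{more than $MN^{d+1}$ jumps}\big)=-\infty .
\end{equation}

\section{Tilted walks and the upper bounds}\label{s:upper}

\subsection{The key lemma}

Cut a cube into smaller ones and ignore the collisions between particles that start in different parts. This shows that $W$ is submultiplicative in space, so that
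$$
H_T(\zeta):=\lim_{\ell\to\infty}\frac{\ln W(\ell,T;\zeta)}{T\ell^d}
=\inf_\ell\frac{\ln W(\ell,T;\zeta)}{T\ell^d}
$$
exists, and $H=\inf_TH_T$. The functions $\ln W$ and $H_T$ are convex in $\zeta$. Taking $A$ empty, or ignoring all collisions, gives
\begin{equation}\label{apriori}
0\leq\frac{\ln W(\ell,T;\zeta)}{T\ell^d}\leq(u+\psi(p))_+ .
\end{equation}

Fix a constant vector $\zeta_0=(u,p)$. By Chernoff's bound there is $K\geq1$ such that, for all $T\geq1$,
$$
E_{\{0\}}\big[e^{uT+p\cdot Z_0(T)};\mbox{ more than $KT$ jumps up to time $T$}\big]\leq1 .
$$
Let $B$ be a cube of side $w$, let $0<h\leq w$, and take $\Xi_N$ on the time interval $[0,h]$. Call a particle {\em slow} if it makes at most $KhN$ jumps up to time $hN$, and set
$$
\W_N(B):=\max_{A\subset NB}E_A\big[e^{N^{d+1}\langle\zeta_0,\Xi_N\rangle};\ \tau>hN,\mbox{ all particles are slow}\big].
$$
Summing over the set of fast particles, and ignoring their collisions, we get
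\begin{equation}\label{slow}
W(wN,hN;\zeta_0)\leq2^{(wN)^d}\W_N(B).
\end{equation}

\begin{lmm}\label{key}
We have $H_T\to H$ as $T\to\infty$ along the integers. In particular $H$ is finite and convex. For every test function $\zeta$ and every $R>0$,
\begin{equation}\label{keyest}
\limsup_{N\to\infty}\frac1{N^{d+1}}\ln\sup_{|A|\leq RN^d}
E_A\big[e^{N^{d+1}\langle\zeta,\Xi_N\rangle};\ \tau>tN\big]
\leq\int_0^t\!\!\int H(\zeta).
\end{equation}
Moreover, with $C$ depending only on $\zeta_0$ and $d$,
\begin{equation}\label{box}
-o(1)\leq\frac{\ln\W_N(B)}{N^{d+1}}-hw^dH(\zeta_0)\leq Ch^2w^{d-1}+o(1).
\end{equation}
\end{lmm}

\proof
Fix $T$ and $\ell$, and apply the Markov property at the multiples of $T$. The last incomplete interval contributes a factor $e^{O(N^d)}$.

On the interval $[kT,(k+1)T]$, group the particles according to the cube $\ell\alpha+\{1,\dots,\ell\}^d$ in which they begin it, and ignore collisions between groups. In group $\alpha$ replace $\zeta$ by the constant $\zeta_{k,\alpha}:=\zeta(kT/N,\ell\alpha/N)$. For a particle making $J$ jumps, this changes the exponent by at most
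$$C(T+J)\min\{1,(\ell+T+J)/N\}.$$
A group has at most $\ell^d$ particles. By dominated convergence it therefore contributes at most $W(\ell,T;\zeta_{k,\alpha})+o(1)$, uniformly in $k$, $\alpha$ and the configuration. There are at most $RN^d$ non-empty groups, $W\geq1$, and $W(\ell,T;0)=1$. So the left side of (\ref{keyest}) is at most the limit of a Riemann sum, namely $\iint\ln W(\ell,T;\zeta)/(T\ell^d)$. Letting $\ell\to\infty$ and using (\ref{apriori}), we get (\ref{keyest}) with $H_T$ in place of $H$.

Apply this on $[0,h]$ to $\zeta=\chi(x)\zeta_0$. Here $0\leq\chi\leq1$ equals 1 on the $Kh$-neighbourhood of $B$, which slow particles cannot leave, and vanishes outside its $(K+1)h$-neighbourhood. By convexity $H_T(\chi\zeta_0)\leq H_T(\zeta_0)$. With (\ref{slow}) we obtain
$$
hw^dH_{hN}(\zeta_0)-o(1)\leq\frac{\ln\W_N(B)}{N^{d+1}}
\leq h\big(w^d+Chw^{d-1}\big)H_T(\zeta_0)+o(1).
$$
Taking $h=1$ and then $w\to\infty$ gives $\limsup_NH_N\leq H_T$ for every $T>0$. Hence $H_N\to H$. Both (\ref{keyest}) and (\ref{box}) now follow by letting $T\to\infty$.
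\qed

\subsection{The Lagrangian}

\begin{lmm}\label{lag}
The function $\Lag$ is convex, lower semicontinuous and non-negative, and it is infinite for $\rho\notin[0,1]$. Moreover:
\begin{itemize}
\item[i)] $\Lag(\rho,0)\leq\rho$ for $0\leq\rho\leq1$, and $\Lag(\rho,j)\geq p\cdot j-\rho\psi(p)$ for all $p$;
\item[ii)] $\Lag$ is finite, hence continuous, on $\mathcal D$;
\item[iii)] for every integer $\ell\geq1$ there is $c_\ell>0$ such that $\Lag(\rho,j)\geq c_\ell(\rho-\ell^{-d})_+$.
\end{itemize}
\end{lmm}

\proof
A full cube in which nobody jumps gives $H(u,p)\geq(u-1)_+$. With (\ref{apriori}) this yields the first assertions and i).

Let $k\geq2$ and let $e$ be a unit lattice vector. On each line parallel to $e$, occupy either one site in $k$ or all but one site in $k$, periodically. In at most $k$ successive rounds of jumps to empty sites, every particle can move by $e$. Repeating this $v$ times per unit of time gives
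$$H(u,p)\geq\rho\,\big(u+v\,p\cdot e-C(k,v)\big)\quad\mbox{for }\rho\in\{1/k,\,1-1/k\}.$$
So $\Lag(\rho,\rho ve)<\infty$ for these $\rho$ and all $v>0$, and ii) follows by convexity.

Two particles starting in $\{1,\dots,\ell\}^d$ avoid each other up to time 1 with probability at most some $q\in(0,1)$. Forming disjoint pairs, we get $P_A(\tau>1)\leq q^{\lfloor|A|/2\rfloor}$. For $u:=-\frac12\ln q$ this gives $W(\ell,1;(u,0))\leq e^u$. Thus $H(u,0)\leq u\ell^{-d}$, which proves iii).
\qed

\subsection{Upper bounds in Theorem \ref{thm1}}

Since $H$ is finite and convex with $H(0)=0$, the usual duality for integral functionals gives, for $\xi\in\mathcal M$,
\begin{equation}\label{dual}
\sup_\zeta\Big\{\langle\zeta,\xi\rangle-\iint H(\zeta)\Big\}
=\begin{cases}\iint\Lag(\xi)&\mbox{if $\xi$ is absolutely continuous,}\\
+\infty&\mbox{otherwise.}\end{cases}
\end{equation}
Indeed, test functions concentrated near a singular part make the supremum infinite. In the absolutely continuous case one approximates bounded measurable $\zeta$ of compact support by test functions, and then uses monotone convergence.

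The continuity equation is a closed linear condition, so $S$ is convex and lower semicontinuous. By Lemma \ref{lag}-i), the total variation is bounded on each level set of $S$. Balls for the total variation are compact in $\mathcal M$, so the level sets are compact. The static flow $(\mu,0)$ gives $I_t(\mu)\leq tm$. The minimum is attained, and Lemma \ref{lag}-iii) then gives $I_t(\mu)>0$.

By (\ref{poisson}) we may assume that there are at most $MN^{d+1}$ jumps, so that $\Xi_N$ lies in a compact set. Taylor's formula then gives, for smooth $\varphi$ with compact support,
\begin{equation}\label{ce}
\frac1{N^d}\sum_{x\in A_N}\Big[\varphi\Big(t,\frac{Z_x(tN)}N\Big)-\varphi\Big(0,\frac xN\Big)\Big]
=\langle(\partial_s\varphi,\nabla\varphi),\Xi_N\rangle+O(M/N).
\end{equation}
If $\xi$ violates the continuity equation or the initial condition, then by (\ref{ce}) it has a neighbourhood that $\Xi_N$ cannot enter for large $N$. On the event $\{Z(tN)=A'_N\}$, the same is true of a flow with $\rho_t\neq\nu$. For any other $\xi$ and any $c<S(\xi)$, Markov's inequality, (\ref{keyest}) and (\ref{dual}) give a neighbourhood $O$ of $\xi$ such that
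$$P_{A_N}(\tau>tN,\ \Xi_N\in O)\leq e^{-cN^{d+1}}$$
for large $N$. A finite covering proves the upper bounds in i) and ii).

\section{From homogeneous flows to general flows}\label{s:lower}

\subsection{Rearranging the particles}

\begin{lmm}\label{route}
Consider disjoint lattice boxes with sides at most $k$. Let $A$ and $A'$ agree outside the boxes and have the same number of points in each of them. Put $q:=|A\setminus A'|$. For every $T>0$, with $P_A$-probability at least
$$\exp\{-|A|T-Cqk\ln(2+k/T)\},$$
we have $\tau>T$ and $Z(T)=A'$, and at most $Cqk$ jumps occur up to time $T$. Here $C=C(d)$.
\end{lmm}

\proof
A {\em round} is a set of disjoint nearest neighbour transpositions. We claim that a product of $q$ disjoint transpositions of a box can be written with $Ck$ rounds containing $Cqk$ transpositions in all.

A permutation of a segment of length at most $k$ which moves $q$ points has at most $qk$ inversions. Odd--even transposition sort realizes it in $k$ rounds, with one transposition per inversion \cite[\S5.3.4]{Kn}. This gives the claim in dimension one.

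In higher dimension, call {\em rows} the lines of the box in the first direction, and let $k_1$ be their length. Transpositions within a row are handled as above. The others are the edges of a multigraph on the rows, of degree at most $k_1$. Colour the edges properly, greedily, with $2k_1$ colours. Treat them in two batches, each using $k_1$ colours, which we identify with the positions in a row. For one batch, permute each row so as to bring every endpoint to the position given by its colour. This needs to move at most twice as many points as there are endpoints. Each transposition now lies in a hyperplane orthogonal to the rows. Perform them by induction on the dimension, and then undo the row permutations. This proves the claim.

In each box, pair the points of $A\setminus A'$ with those of $A'\setminus A$, and apply the claim in all boxes at once. Drop the transpositions of two empty or two occupied sites. What remains is a sequence of $R\leq Ck$ rounds with $J\leq Cqk$ jumps to empty sites. Give each round a time $T/R$. The probability that exactly these jumps occur, each in its round, is $e^{-|A|T}(T/(2dR))^J$.
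\qed

\begin{dfn}
Let $\sigma$ and $\sigma'$ be profiles of the same mass $m$. We say that $\sigma$ is {\em transferred to $\sigma'$ in time $\theta$ at price $c$} if the following holds for all $c'>c$ and all sequences $(A_N)$, $(A'_N)$ with these profiles and $|A_N|=|A'_N|$. For large $N$, with probability at least $\exp\{-(\theta m+c')N^{d+1}\}$, the particles go from $A_N$ to $A'_N$ in time $\theta N$, without collision and with at most $c'N^{d+1}$ jumps.
\end{dfn}

Every profile of mass $m$ is the profile of a sequence with prescribed cardinalities $(m+o(1))N^d$. So transfers can be composed, and their times and prices add up.

\begin{lmm}\label{transfer}
If the profiles $\sigma$ and $\sigma'$ have the same mass in each cube of a grid of mesh $r$, then $\sigma$ is transferred to $\sigma'$ in any time $\theta>0$ at price
$$Cr\,\|\sigma-\sigma'\|_1\ln(2+r/\theta).$$
Consequently, let $\sigma_k\to\sigma$ weakly, where all these profiles have the same mass and are supported in one cube. Then, for fixed $\theta$, transfers between $\sigma$ and $\sigma_k$, in either direction, can be made at prices tending to $0$.
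\end{lmm}

\proof
Refine the grid into one of mesh $\delta$. We use Lemma \ref{route} three times, each for a time $\theta N/3$.

First move $o(N^d)$ particles, within a single box of side $O(N)$, so that each cube of side $rN$ holds the same number as in $A'_N$. The price is zero. Next move at most $(\|\sigma-\sigma'\|_1+o(1))N^d$ particles within these cubes, so that each cube of side $\delta N$ holds the right number. This has the announced price. Finally rearrange the particles within the small cubes, at price $C\delta m\ln(2+\delta/\theta)$. Let $\delta\to0$.

For the consequence, pass through the averages of $\sigma$ and of $\sigma_k$ over the cubes of a grid of mesh $\delta$. These averages are close in $L^1$ for large $k$, so the first assertion, used with one large cube, connects them at a price tending to 0. Again let $\delta\to0$.
\qed

The next lemma repairs an error in the flux. It is important that its price does not depend on the diameter of the region where the error lives.

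\begin{lmm}\label{flux}
There is $c_0=c_0(d)>0$ with the following property. Let $\sigma$ and $\sigma'$ be profiles with $\sigma-\sigma'=\dv F$, for a compactly supported vector measure $F$. Let $G$ be the $2r$-neighbourhood of the support of $F$. Assume that $\kappa\leq\sigma'\leq1-\kappa$ on $G$, and that
$$|F|(Q)\leq c_0\kappa^2r^{d+1}\quad\mbox{for every cube $Q$ of side $r$.}$$
Then each of $\sigma$, $\sigma'$ is transferred to the other in any time $\theta$ at price $Cr|G|\ln(2+r/\theta)$.
\end{lmm}

\proof
Take a smooth non-negative partition of unity $\chi_\alpha(x)=\chi(x/r-\alpha)$, $\alpha\in\Z^d$, with $\chi$ supported in $(-1,1)^d$. Put
$$
m_\alpha:=\int\chi_\alpha\sigma,\qquad m'_\alpha:=\int\chi_\alpha\sigma',\qquad
f_{\alpha\beta}:=\int(\chi_\alpha\nabla\chi_\beta-\chi_\beta\nabla\chi_\alpha)\cdot dF .
$$
Then $f_{\alpha\beta}=-f_{\beta\alpha}$ and $m_\alpha-m'_\alpha=\sum_\beta f_{\alpha\beta}$. If the support of $\chi_\alpha$ misses that of $F$, then $\chi_\alpha\sigma=\chi_\alpha\sigma'$ and all $f_{\alpha\beta}$ vanish, and we leave this $\alpha$ alone. For the other $\alpha$ we have $m'_\alpha\geq\kappa r^d$, so that $\sum_\beta|f_{\alpha\beta}|\leq\kappa m'_\alpha$ if $c_0$ is small enough.

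Start from $\sigma=\sum_\alpha\chi_\alpha\sigma$. First replace each term $\chi_\alpha\sigma$ by $\lambda_\alpha\chi_\alpha\sigma'$, with $\lambda_\alpha=m_\alpha/m'_\alpha$. Then, for each pair $\{\alpha,\beta\}$, subtract $f_{\alpha\beta}/m'_\alpha$ from $\lambda_\alpha$ and $f_{\beta\alpha}/m'_\beta$ from $\lambda_\beta$. At the end all $\lambda_\alpha$ equal 1, and we have reached $\sigma'$.

Throughout, $|\lambda_\alpha-1|\leq\kappa$, so every intermediate function takes its values in $[0,1]$. Each operation preserves mass and takes place in $G$, inside the cube $r\alpha+[-2r,2r)^d$. Sort the operations according to $\alpha$ modulo 4 and to $\beta-\alpha$. This gives a bounded number of classes, and Lemma \ref{transfer} with mesh $4r$ applies to each class. The reverse order gives the reverse transfer.
\qed

\subsection{Homogeneous flows}

\begin{dfn}\label{real}
A pair $(\bar\xi,c)\in\R^{1+d}\times[0,\infty)$ is {\em realizable} if there is $K\geq1$ with the following property. For every cube $B$ of side $w$ and every $0<h\leq w$, there are sets $A_N\subset NB$ and events $G_N\subset\{\tau>hN\}$, depending on the paths up to time $hN$, such that:
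\begin{itemize}
\item[a)] $\liminf N^{-d-1}\ln P_{A_N}(G_N)\geq-chw^d-Kh^2w^{d-1}$;
\item[b)] on $G_N$ each particle makes at most $KhN$ jumps;
\item[c)] $\langle\zeta,\Xi_N\rangle\to\iint\zeta\cdot\bar\xi$ uniformly on $G_N$, for every test function $\zeta$ supported in $[0,h]\times B^-$.
\end{itemize}
Here $B^-$ is the set of points at distance more than $Kh$ from the complement of $B$.
\end{dfn}

Increasing $K$ weakens all three conditions.

\begin{prp}\label{pieces}
If $H$ is differentiable at $\zeta_0$ and $\bar\xi=\nabla H(\zeta_0)$, then $(\bar\xi,\Lag(\bar\xi))$ is realizable.
\end{prp}

\proof
Take $K$ and $\W_N$ as in section \ref{s:upper}. Fix $\eps>0$ and a finite family $\mathcal T=-\mathcal T$ of test functions supported in $[0,h]\times B^-$. Say that $B$ is {\em good} if $\langle\zeta,\Xi_N-\bar\xi\rangle\leq\eps$ for all $\zeta\in\mathcal T$, and {\em bad} otherwise. When all particles are slow, this depends only on those starting in $NB$. Let $\W_N^{\rm good}(B)$ be defined like $\W_N(B)$, with the further requirement that $B$ is good.

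Let $D$ be a cube made of $M^d$ translates of $B$, and define good translates by translating $\mathcal T$. Suppose that $k\geq M^d/2$ given translates are bad, as witnessed by given translated test functions $\zeta_1,\dots,\zeta_k$. Let $\lambda>0$. We use Markov's inequality and (\ref{keyest}), with the test function $\chi\zeta_0+\lambda\sum_i\zeta_i$, where $\chi$ is a cutoff for $D$ as in the proof of Lemma \ref{key}. The contribution of our event to $\W_N(D)$ is at most $\exp\{(\Gamma+o(1))N^{d+1}\}$, where
$$
\Gamma=h|D|H(\zeta_0)+CM^{d-1}
+\sum_{i=1}^k\Big(\iint\big[H(\zeta_0+\lambda\zeta_i)-H(\zeta_0)-\lambda\zeta_i\cdot\bar\xi\big]-\lambda\eps\Big)
$$
and $C$ does not depend on $M$ or $\lambda$. By differentiability, we can fix $\lambda$ so that each term of the sum is at most $-\lambda\eps/2$. For large $M$ we then have $\Gamma<h|D|H(\zeta_0)$.

The number of choices of translates and witnesses does not depend on $N$. By the lower bound in (\ref{box}) for $D$, at least half of $\W_N(D)$ therefore comes from trajectories with at least $M^d/2$ good translates. Ignoring collisions between particles from different translates, we get
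$$
\W_N(D)\leq2^{M^d+1}\max_{k\geq M^d/2}\W_N^{\rm good}(B)^k\,\W_N(B)^{M^d-k}.
$$
Use (\ref{box}) from below for $D$ and from above for $B$. Since $M^d-k\leq k$, we find
$$
\liminf_{N\to\infty}\frac{\ln\W_N^{\rm good}(B)}{N^{d+1}}\geq hw^dH(\zeta_0)-Ch^2w^{d-1},
$$
where $C$ depends only on $\zeta_0$ and $d$.

Now let $\eps\to0$, and let $\mathcal T$ increase to a countable dense family, slowly enough as $N\to\infty$. This produces sets $A_N$ and events $G_N$ that satisfy b), c) and the last bound.

The particles starting within distance $(2K+1)hN$ of the boundary of $NB$ contribute at most $Ch^2w^{d-1}$ to the total variation of $\Xi_N$. Hence, by c),
$$\langle\zeta_0,\Xi_N\rangle\leq hw^d\,\zeta_0\cdot\bar\xi+Ch^2w^{d-1}+o(1)\quad\mbox{on }G_N .$$
Since $\Lag(\bar\xi)=\zeta_0\cdot\bar\xi-H(\zeta_0)$, property a) follows after increasing $K$.
\qed

\begin{lmm}\label{hull}
For every compact $\mathcal K\subset\mathcal D$ and every $\eps>0$, there is a finite family of realizable pairs $(\xi_k,c_k)$, with $\xi_k\in\mathcal D$, such that each $\xi\in\mathcal K$ is a convex combination $\sum\lambda_k\xi_k$ with $\sum\lambda_kc_k\leq\Lag(\xi)+\eps$.
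\end{lmm}

\proof
Keeping all particles still shows that $((\rho,0),\rho)$ is realizable for $0<\rho<1$.

If $(\bar\xi,c)$ is realizable, then so is $((1-\delta)\bar\xi,c)$ for $0<\delta<1$. To see this, delete each particle independently with probability $\delta$. On $G_N$ each particle contributes $O(N^{-d})$ to $\langle\zeta,\Xi_N\rangle$. By Chebyshev's inequality, the remaining particles satisfy c) for $(1-\delta)\bar\xi$ with probability tending to 1, for any fixed tolerance and finitely many $\zeta$. By Fubini's theorem, some deterministic subset of $A_N$ does so on an event of probability at least $P_{A_N}(G_N)/2$. A diagonal argument concludes.

Let $g(\xi)$ be the infimum of $\sum\lambda_kc_k$ over all representations of $\xi$ as a finite convex combination of realizable $\xi_k\in\mathcal D$. It is a non-negative convex function. Let $\zeta_0$ and $\bar\xi$ be as in Proposition \ref{pieces}. By Lemma \ref{lag}, either $\bar\xi=0$ or the density of $\bar\xi$ lies in $(0,1]$. In both cases, the two observations above show that $(\bar\xi,\Lag(\bar\xi))$ is in the closure of the epigraph of $g$. So the Legendre transform of $g$ satisfies
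$$g^*(\zeta)\geq H(\zeta_0)+\nabla H(\zeta_0)\cdot(\zeta-\zeta_0).$$
Points of differentiability are dense and $\nabla H$ is locally bounded. Hence $g^*\geq H$, and $g^{**}\leq\Lag$.

Since $\Lag$ is finite on the open set $\mathcal D$, this set lies in the interior of the domain of $g$, where $g=g^{**}$ \cite[\S\S7, 12]{Ro}. Thus $g\leq\Lag$ on $\mathcal D$. Cover $\mathcal K$ by finitely many simplices of $\mathcal D$ on which $\Lag$ varies by less than $\eps/2$, and represent each vertex with precision $\eps/2$.
\qed

\subsection{Laminates}

Call a flow $\xi$ {\em regular} if there is an open cube $U$ such that:
\begin{itemize}
\item $\xi$ is smooth, with values in $\mathcal D$, on $[0,t]\times\overline U$;
\item $\xi$ vanishes outside this set;
\item $j$ vanishes near $[0,t]\times\partial U$.
\end{itemize}

\begin{lmm}\label{lam}
Let $\xi$ be regular. Let $(\xi_k,c_k)$ be given by Lemma \ref{hull} for the range of $\xi$ on $[0,t]\times\overline U$ and some $\eps>0$. For all $\kappa,\eta>0$, every neighbourhood of $\xi$ in $\mathcal M$ contains a regular flow $\tilde\xi$ with these properties:
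\begin{itemize}
\item[i)] $\tilde\xi=\xi$ outside a compact subset of $(0,t)\times U$;
\item[ii)] on $[0,t]\times\overline U$, $\tilde\xi$ is within distance $\kappa$ of the convex hull of the $\xi_k$;
\item[iii)] there are finitely many disjoint closed cubes $\Omega_i$, filling $(0,t)\times U$ up to volume $\eta$, such that $\tilde\xi$ equals some $\xi_{k(i)}$ on $\Omega_i$, and
$$\sum_ic_{k(i)}|\Omega_i|\leq S(\xi)+2\eps t|U| .$$
\end{itemize}
\end{lmm}

\proof
The continuity equation says that $\xi$ is divergence-free in the variable $y=(s,x)\in\R^{1+d}$. For an antisymmetric matrix field $M$, the field $(\Dv M)_k:=\sum_l\partial_lM_{kl}$ is divergence-free. If $M$ is uniformly small and compactly supported in $(0,t)\times U$, then $\Dv M$ is close to 0 in $\mathcal M$. We only add fields of this form. Below, $\chi$ is a smooth cutoff with values in $[0,1]$, supported inside the cube under consideration and equal to 1 on all but a small fixed fraction of it.

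{\bf First step: making the flow locally constant.} Fill most of $(0,t)\times U$ by cubes of side $\delta$. In one of them, with centre taken as origin, put $V:=\xi-\xi(0)$ and
$$
M_{kl}(y):=\int_0^1\lambda^{d-1}\big(V_k(\lambda y)y_l-V_l(\lambda y)y_k\big)\,d\lambda .
$$
Then $\Dv M=V$ and $|M|\leq C\delta^2$. Hence
$$\xi-\Dv(\chi M)=(1-\chi)\xi+\chi\,\xi(0)+O(\delta),$$
and this field equals $\xi(0)$ on most of the cube.

{\bf Second step: splitting a constant.} Suppose that the field equals $\lambda\xi'+(1-\lambda)\xi''$ on a cube. Put $v:=\xi'-\xi''$ and choose a unit vector $e\in\R^{1+d}$ orthogonal to $v$. Let $f$ be smooth and 1-periodic, with $-\lambda\leq f'\leq1-\lambda$. Choose it so that $f'=1-\lambda$ on a fraction close to $\lambda$ of the period, and $f'=-\lambda$ on a fraction close to $1-\lambda$. For large $n$, add
$$
\Dv\Big(\frac{\chi(y)f(n\,e\cdot y)}n\,(v\otimes e-e\otimes v)\Big)
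=\chi(y)f'(n\,e\cdot y)\,v+O(1/n).
$$
The new field stays within $O(1/n)$ of the segment $[\xi',\xi'']$. It equals $\xi'$ and $\xi''$ on regions whose relative volumes are close to $\lambda$ and $1-\lambda$. Fill most of these regions by disjoint closed cubes.

Write each constant of the first step as $\sum\lambda_k\xi_k$, as in Lemma \ref{hull}, and split off the $\xi_k$ one at a time by the second step. There are finitely many stages, and the errors at each stage are as small as we wish. Since $\Lag(\xi)$ is continuous on $[0,t]\times\overline U$, the lemma follows.
\qed

\subsection{Gluing the pieces}

Say that a flow $\xi$ is {\em attainable at cost $c$} if, for every neighbourhood $O$ of $\xi$ and every sequence $(A_N)$ of profile $\rho_0$,
$$\liminf_{N\to\infty}\frac1{N^{d+1}}\ln P_{A_N}(\tau>tN,\ \Xi_N\in O)\geq-c .$$
When $\rho_t$ has compact support, we ask that this remain true with the further requirement $Z(tN)=A'_N$, for any sequence $(A'_N)$ of profile $\rho_t$ with $|A'_N|=|A_N|$.

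Our constructions take slightly too long, so we will speed them up. On a time interval $[0,T]$, the law of $n$ walks of rate $\lambda>1$ has density $\lambda^Je^{-(\lambda-1)nT}$ with respect to that of rate 1 walks, where $J$ is the number of jumps. Therefore, for an event with at most $MN^{d+1}$ jumps,
\begin{equation}\label{speed}
P(\mbox{the event sped up by the factor $\lambda$})\geq\lambda^{-MN^{d+1}}P(\mbox{the event}).
\end{equation}

\begin{prp}\label{glue}
Every regular flow $\xi$ is attainable at cost $S(\xi)$.
\end{prp}

\proof
Fix $\eps>0$ and the family $(\xi_k,c_k)$ of Lemma \ref{lam}. Choose $\kappa$ and $K$ so that the $\kappa$-neighbourhood of the convex hull of the $\xi_k$ lies in
$$\{\kappa\leq\rho\leq1-\kappa,\ |j|\leq K\},$$
and so that Definition \ref{real} holds with this $K$ for every pair of the family. Fix $\gamma,\eta>0$. Take $\tilde\xi=(\tilde\rho,\tilde\jmath)$ from Lemma \ref{lam}, as close to $\xi$ as required. Let $h$ be small, with $t/h$ an integer. Terms $O(h)$ below are uniform in $N$ and in the time step, but may depend on all the preceding choices. We are bounding a lower limit, so we may pass to subsequences of $N$.

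For each multiple $s$ of $h$ in $[0,t]$, fix a sequence $(A^s_N)$ of profile $\tilde\rho_s$ and cardinality $|A_N|$. Take $A^0_N=A_N$ and $A^t_N=A'_N$. We lead the particles from $A_N^s$ to $A_N^{s+h}$, in time $(1+2\gamma)hN$ and in three steps.

Let $B_i$ be the spatial projections of those $\Omega_i$ whose time interval contains $[s,s+h]$. Their distances from each other and from $\partial U$ are bounded below independently of $h$. Let $B_i^+$ be the closed $2Kh$-neighbourhood of $B_i$, and put $v_s:=|U\setminus\bigcup_iB_i|$. Then
\begin{equation}\label{vs}
\sum_shv_s\leq\eta+O(h).
\end{equation}
Let $A_N^i$ and $G_N^i$ realize $(\xi_{k(i)},c_{k(i)})$ in $B_i$ for the duration $h$. We may assume that $(A^i_N)$ has a profile $\mu_i$. By property c) and (\ref{ce}), $\mu_i=\tilde\rho_s$ on $B_i^-$.

{\bf First step: making room.} The function $g_i:=(\mu_i-\tilde\rho_s)1_{B_i^+}$ is bounded by 1. It is supported in the shell $B_i^+\setminus B_i^-$, of thickness $3Kh$. Let $b:=C_1h\geq Kh$. To each point $x$ of the shell attach, measurably, a cube $Q_x$ of side $b$, disjoint from $B_i^+$ and contained in the $Cb$-neighbourhood of $x$. Put
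$$
\hat g_i:=\int g_i(x)\,b^{-d}1_{Q_x}\,dx,\qquad
\sigma_0:=\tilde\rho_s+\sum_i(g_i-\hat g_i).
$$
We have $|\hat g_i|\leq CKh/b\leq\kappa$ for a suitable $C_1=C_1(K,\kappa)$. So, for small $h$, $\sigma_0$ is a profile, and it equals $\mu_i$ on $B_i^+$.

Moving the mass $g_i(x)dx$ to $Q_x$ along straight lines gives $\sigma_0-\tilde\rho_s=\dv F_0$. The measure $F_0$ is supported within distance $Cb$ of the shells. For every cube $Q$ of side $r\geq b$,
$$|F_0|(Q)\leq Cb\,Khr^{d-1}\leq CKhr^d .$$
Take $r:=C_2h$, with $C_2=C_2(K,\kappa)$ so large that bounds of this form imply the hypothesis of Lemma \ref{flux}. That lemma transfers $\tilde\rho_s$ to $\sigma_0$ in time $\gamma h$, at price $O(h^2)$. As target we take the union of the $A_N^i$ and of a set of {\em parked} particles outside $N\bigcup_iB_i^+$, whose number is adjusted to get the total $|A_N|$.

{\bf Second step: running the pieces.} For a time $hN$, require that all the events $G_N^i$ occur and that the parked particles do not move. These events are independent. By property b) they imply that there is no collision. The probability of their intersection is at least
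$$
\exp\Big\{-N^{d+1}h\Big(\sum_ic_{k(i)}|B_i|+v_s+O(h)\Big)\Big\}.
$$

{\bf Third step: repairing the flux.} Take any sequence of outcomes of the second step. Along a subsequence, the final sets have a profile $\sigma_1$, and the time integrals of the currents converge to a vector measure $F_1$. By (\ref{ce}), $\sigma_1-\sigma_0=-\dv F_1$. By b), $F_1$ is supported in $\bigcup_iB_i^+$ and $|F_1|(Q)\leq CKhr^d$. By c), $F_1=\int_s^{s+h}\tilde\jmath$ on each $B_i^-$. Thus
$$
\sigma_1-\tilde\rho_{s+h}=\dv F,\qquad F:=F_0-F_1+\int_s^{s+h}\tilde\jmath ,
$$
and $|F|(Q)\leq CKhr^d$.

The measure $F$ vanishes in each $B_i$, except within distance $O(h)$ of its boundary, and it vanishes near $\partial U$ and outside $U$. So Lemma \ref{flux} applies, with $G\subset U$ and $|G|\leq v_s+O(h)$. It transfers $\sigma_1$ to $\tilde\rho_{s+h}$ in time $\gamma h$, at price $C_3h(v_s+O(h))$, where $C_3=C_3(K,\kappa,\gamma)$. This bound does not depend on the outcomes or on the subsequence. It therefore holds uniformly over the outcomes of the second step, since otherwise we could select a sequence of outcomes violating it. As target we take $A_N^{s+h}$.

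{\bf Conclusion.} Chain these steps by the Markov property, and use (\ref{vs}) and Lemma \ref{lam}-iii). After increasing $C_3$, we obtain a collision-free event of duration $(1+2\gamma)tN$, with probability at least
$$
\exp\big\{-N^{d+1}\big(S(\xi)+2\eps t|U|+2\gamma tm+C_3\eta+O(h)\big)\big\}.
$$
It has at most $(Kt|U|+C_3\eta+O(h))N^{d+1}$ jumps. Speed it up by the factor $1+2\gamma$, using (\ref{speed}).

On the resulting event, consider the part of $\Xi_N$ produced during the second steps inside the sets $B_i^-$. By c), it converges to the corresponding part of $\tilde\xi$, up to time shifts of order $h$ and a factor $1+2\gamma$ on the density. The remaining parts of $\Xi_N$ and of $\tilde\xi$ have total variation at most $2\gamma tm+C_3\eta+O(h)$, again after increasing $C_3$. Letting $h$, $\eta$, $\gamma$ and $\eps$ tend to 0, in this order, proves the proposition.
\qed

\subsection{Lower bounds in Theorem \ref{thm1}}

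We must show that every flow of finite action is attainable at cost $S(\xi)$.

\begin{lmm}\label{closure}
Let $\xi^k\to\xi$ be flows of the same mass, with $\xi^k$ attainable at cost $c_k$. Assume that $\rho^k_0\to\rho_0$ weakly, with supports in a fixed cube. If $\rho_t$ has compact support, assume the same for $\rho^k_t\to\rho_t$. Then $\xi$ is attainable at cost $\liminf c_k$.
\end{lmm}

\proof
We may assume that the $c_k$ converge to a finite limit. Fix a small $\theta>0$ and then a large $k$. Transfer $\rho_0$ to $\rho_0^k$ in time $\theta$, and follow $\xi^k$. If the final set is prescribed, then transfer $\rho_t^k$ to $\rho_t$ in time $\theta$. By Lemma \ref{transfer} the prices tend to 0 as $k\to\infty$.

By (\ref{poisson}) we may keep only trajectories with at most $MN^{d+1}$ jumps, where $M$ does not depend on $\theta$ or $k$. Speed up to fit the time $tN$. By (\ref{speed}) this costs at most $2M\theta/t$. For each test function $\zeta$, the transfers and the speeding up change $\langle\zeta,\Xi_N\rangle$ by at most a constant times the sum of $\theta(1+M)$ and the prices. Let $k\to\infty$ and then $\theta\to0$.
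\qed

{\bf First step: flows with compact support.} Extend such a flow by $(\mu,0)$ to negative times. Mollify it in space and time, at scale $\delta$, with a kernel that involves only past times. Call the result $\xi^\delta$. By Jensen's inequality and Lemma \ref{lag}-i), its action is at most $S(\xi)+\delta m$.

Let $U$ be an open cube with $|U|\geq2m$, whose interior contains the spatial supports of the $\xi^\delta$, $\delta\leq1$. The flows
$$(1-\delta)\,\xi^\delta+\delta\,\big(m|U|^{-1}1_U,\,0\big)$$
are regular, have mass $m$, and have action at most $S(\xi)+\delta m(1+t)$. Proposition \ref{glue} and Lemma \ref{closure} show that $\xi$ is attainable at cost $S(\xi)$.

{\bf Second step: general flows.} By Lemma \ref{lag}-i), $j$ vanishes where $\rho$ does. So $j=\rho v$ with $\iint|v|\rho<\infty$. Under this condition, the superposition principle \cite[Theorem 3.4]{AC} says that the $\rho_s$ are the time marginals of a measure on the integral curves of $v$.

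Keep only the curves that stay in the ball of radius $R$. This gives a flow $\vartheta_R\,\xi$ with compact support, where $0\leq\vartheta_R(s,x)\leq1$. Its mass $m_R$ tends to $m$ as $R\to\infty$. By convexity and $\Lag(0)=0$, we have $\Lag(\vartheta_R\xi)\leq\Lag(\xi)$.

Given $\delta>0$, choose $R$ so that $m-m_R\leq\delta m$, and consider
$$(1-\delta)\,\vartheta_R\,\xi+\delta\,(\beta,0).$$
Here $\beta$ is the multiple of the indicator of a fixed cube of volume $2m$ for which the total mass is $m$. Then $0\leq\beta\leq1$, and this flow has compact support and action at most $S(\xi)+2\delta mt$. As $\delta\to0$, these flows satisfy the hypotheses of Lemma \ref{closure}. So $\xi$ is attainable at cost $S(\xi)$.

This proves the lower bounds in i) and ii). The limit in ii) is finite by Lemma \ref{transfer}, applied with one large cube. Theorem \ref{thm1} is proved.
\qed

\section{From finite to infinite time}\label{s:escape}

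In this section $d\geq3$. A configuration is {\em $a$-spaced} if its points are at Euclidean distance at least $a$ from each other.

\subsection{The escape of a dilute cloud}

\begin{lmm}\label{escape}
There are $a_0\geq2$ and $C$, depending only on $d$, such that every $a$-spaced set $A$ with $a\geq a_0$ and $n\geq2$ points satisfies
$$
P_A(\tau=\infty)\geq\exp\big\{-Cn\big(n^{1/d}a^{1-d/2}\ln a+\ln^2n\big)\big\}.
$$
\end{lmm}

\proof
We use the standard bounds on the transition kernel of one walk:
$$
p_s(x)\leq C(1+s)^{-d/2}e^{-c|x|/\sqrt{1+s}},\qquad
p_s(x)\geq cs^{-d/2}\ \mbox{ for $s\geq1$, $|x|\leq\sqrt s$.}
$$

{\bf First step: one time slice.} Let $(x_i)$ and $(x'_i)$ be $b$-spaced configurations of $n$ points. Let $T=c_1b^d\geq1$, and assume that $|x_i-x'_i|\leq\sqrt T$ for all $i$. We claim that, for a small enough $c_1=c_1(d)$,
\begin{equation}\label{slice}
P\big(\mbox{each particle goes from $x_i$ to $x'_i$ in time $T$, and }\tau>T\big)\geq\big(cT^{-d/2}\big)^n .
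\end{equation}

The endpoints have probability at least $(cT^{-d/2})^n$. Given the endpoints, the particles are independent bridges. On $[0,T/2]$ each bridge has a bounded density with respect to the free walk from $x_i$. The same holds for its time reversal, with respect to the free walk from $x'_i$. Two free walks that meet stay together for a unit of time with probability bounded below. So the probability $q_{ij}$ that bridges $i$ and $j$ meet satisfies
$$
q_{ij}\leq C\int_0^{T+1}\big(p_{2s}(x_i-x_j)+p_{2s}(x'_i-x'_j)\big)\,ds .
$$
For a $b$-spaced configuration, the upper bound on the kernel gives $\sum_{j\neq i}p_s(x_i-x_j)\leq Cb^{-d}$, uniformly in $s$. Hence $\sum_{j\neq i}q_{ij}\leq Cc_1\leq1/8$.

The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} concerns events $E_k$ indexed by the vertices of a graph, each independent of the family of its non-neighbours. It states that if $P(E_k)\leq z_k\prod_{l\sim k}(1-z_l)$ for some $z_k\in[0,1)$, then none of the events occurs with probability at least $\prod_k(1-z_k)$. Apply it to the meetings of the pairs, two pairs being neighbours when they share a particle, with $z_{ij}=2q_{ij}$. The products over neighbours are at least $1/2$, so the hypothesis holds. The bridges thus avoid each other with probability at least $e^{-n}$, and (\ref{slice}) follows.

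{\bf Second step: expansion.} Write $A=\{x_1,\dots,x_n\}$. Choose distinct lattice points $y_1,\dots,y_n$ with $|y_i|\leq Cn^{1/d}$, numbered so as to maximize $\sum x_i\cdot y_i$. (Such pairings are used in \cite{TMK} to plan collision-free motions.) Then $(x_i-x_j)\cdot(y_i-y_j)\geq0$. So the configuration $(x_i+\lambda y_i)$ is $\max(a,\lambda)$-spaced for every $\lambda\geq0$. After rounding to the lattice it keeps half of this spacing, if $a_0$ is large.

Put $\lambda_0:=0$ and $\lambda_k:=2^ka$ for $k\geq1$. For $\lambda\in[\lambda_k,\lambda_{k+1}]$ the rounded configurations are $b_k$-spaced, with $b_k:=2^{k-1}a$. We cross this interval with at most
$$C\big(1+n^{1/d}b_k^{1-d/2}\big)$$
applications of (\ref{slice}), each of probability at least $e^{-Cn\ln b_k}$. We stop as soon as $b_k\geq C'n^2$. Two walks at distance $b$ ever meet with probability at most $Cb^{2-d}$. So, for a suitable $C'$, a union bound shows that no collision occurs afterwards with probability at least $1/2$. Summing the exponents over $k$ gives the lemma.
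\qed

\subsection{Proof of Theorem \ref{thm2}}

Take $a_0$ to be an integer. Let $n=|A|\geq2$, and cut $\Z^d$ into cubes of side $k=a_0\lceil n^{1/d}\rceil$. Each cube contains at least $n$ points of $a_0\Z^d$. By Lemma \ref{route} with $T=k$, the particles reach a subset of $a_0\Z^d$ without collision with probability at least $e^{-Cnk}$. Lemma \ref{escape} then proves i).

Since $P_{A_N}(\tau=\infty)\leq P_{A_N}(\tau>tN)$, Theorem \ref{thm1} gives the upper bound in ii). With i), it also gives $0<I_\infty(\mu)<\infty$.

For the lower bound, fix an integer $a\geq a_0$ and a large $t$. Let $\xi$ minimize the action on $[0,t]$. By Lemma \ref{lag}-iii) there is $t_0\in(0,t)$ such that
$$
\int(\rho_{t_0}-a^{-d})_+\leq\eps:=\frac{I_\infty(\mu)}{c_at}.
$$
Fix $\delta\in(0,1)$, and cut $\Z^d$ into small cubes $Q$ of side $a\lfloor\delta N/a\rfloor$. Define the {\em surplus} of a set by
$$X(A):=\sum_Q\big(|A\cap Q|-a^{-d}|Q|\big)_+ .$$
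We claim that
\begin{equation}\label{dilute}
\liminf_{N\to\infty}\frac1{N^{d+1}}\ln P_{A_N}\big(\tau>t_0N,\ X(Z(t_0N))\leq2\eps N^d\big)\geq-I_\infty(\mu).
\end{equation}

By Jensen's inequality and conservation of mass, the bound on $X$ holds when the empirical density at time $t_0N$ is close enough to $\rho_{t_0}$, on finitely many smooth functions. Fix a small $\gamma'>0$. For $\gamma$ small enough, the Poisson tail shows that more than $\gamma'N^{d+1}$ jumps occur during $[t_0N,(t_0+\gamma)N]$ with probability at most $\exp\{-(I_\infty(\mu)+1)N^{d+1}\}$. Outside this event, the density at time $t_0N$ is within $O(\gamma')$ of its smooth time averages over that window, on each of our functions. These averages are close to $\rho_{t_0}$ when $\gamma$ is small and $\Xi_N$ is close to $\xi$. So (\ref{dilute}) follows from Theorem \ref{thm1}-i).

Now let $|A|=|A_N|$ and $X(A)\leq2\eps N^d$, and fix $\theta>0$. Group the small cubes into large cubes, of side at most $CaN$, each containing at least $|A|$ points of $a\Z^d$. Here $C$ may depend on $m$. We use Lemma \ref{route} twice, each for a time $\theta N$. First we move the surplus, within the large cubes, to small cubes that have room for it. Then we move all particles to sites of $a\Z^d$, within the small cubes. With Lemma \ref{escape} we obtain, uniformly in such $A$,
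$$
-\frac{\ln P_A(\tau=\infty)}{N^{d+1}}
\leq C\Big(\theta+\eps a\ln\Big(2+\frac a\theta\Big)+\delta\ln\Big(2+\frac\delta\theta\Big)+a^{1-d/2}\ln a\Big)+o(1).
$$
Combine this with (\ref{dilute}) by the Markov property. Then let $N\to\infty$, $\delta\to0$, $t\to\infty$, $\theta\to0$ and $a\to\infty$, in this order.
\qed

\section{Concluding remarks}

\subsection{What is the Lagrangian?}

At zero current it is a familiar quantity. Let $\lambda_\ell(u)$ be the largest eigenvalue of the following symmetric matrix, indexed by the subsets $A$ of $\{1,\dots,\ell\}^d$. Its diagonal entries are $(u-1)|A|$, its entries between sets that differ by one jump are $1/(2d)$, and the others vanish. Up to sign, this is the Hamiltonian of hard-core lattice bosons with chemical potential $u$. Its semigroup describes our walks, weighted by $e^{uT|A|}$ and killed when they collide or leave the cube.

The spectral radius is at most the largest row sum, so $e^{T\lambda_\ell(u)}\leq W(\ell,T;(u,0))$. Conversely, discarding fast particles as in (\ref{slow}) and using symmetry of the matrix gives
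$$W(\ell,T;(u,0))\leq2^{2k^d}e^{T\lambda_k(u)},\qquad k:=\ell+2\lceil KT\rceil .$$
Letting $\ell\to\infty$ and then $T\to\infty$, we get $H(u,0)=\lim\ell^{-d}\lambda_\ell(u)$. Since $H$ is convex and even in $p$, $\Lag(\cdot,0)$ is the Legendre transform of $H(\cdot,0)$. It is thus the ground state energy per site of the hard-core lattice Bose gas, as a function of the density. For $p\neq0$ the corresponding matrix is not symmetric, and we have no closed formula for $H$.

\subsection{What remains open?}

We have not proved that the minimizing flow is unique. Strict convexity of $\Lag$ would give uniqueness, and hence a single limit shape for the conditioned cloud.

Our collisions are meetings on one site, as in \cite{KM,CMP,LTZ}. In \cite{Ga} particles collide as soon as they are neighbours, and there are fixed obstacles. The theorems above do not cover that model. It has the same monotonicity under deletion of particles, but dense configurations can jam, and Lemma \ref{route} would have to be replaced.

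\end{document}
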